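\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\al{\alpha}
\def\ve{\varepsilon}
\def\dl{\delta}
\def\la{\lambda}
\def\ls{\lesssim}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\bP{\bar P}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\supp{\operatorname{supp}}
\def\dive{\operatorname{div}}
\newcommand{\w}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Long time existence of smooth solutions to 2D gravity water waves with non-zero interior vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

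\begin{abstract}
For 2D gravity water waves of infinite depth, small localized irrotational data are known to give global solutions. We study the lifespan when an arbitrary smooth vorticity is placed in a fixed compact part of the fluid. Suppose that the surface and the potential part of the velocity have size $\ve\le\ve_0$, and that the vorticity has supremum $\dl$. We prove that, for any prescribed $\kappa$, the solution exists up to time $\kappa/\dl$ once $\dl$ is small. No relation between $\ve$ and $\dl$ is imposed, and no derivative of the vorticity has to be small. The proof rests on a cubic energy estimate for a good unknown which contains the vorticity, on improved decay of the waves above the vortex, and on a normal form for the particle paths.
\end{abstract}

\tableofcontents

\section{Introduction}

The 2D gravity water wave equations of infinite depth are
\begin{equation}\label{Euler}
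\left\{\begin{aligned}
&\p_tv+v\cdot\nabla v+\nabla p=-(0,1),\quad \dive v=0&&\text{in }\Omega_t=\{x_2<\eta(t,x_1)\},\\
&p=0,\quad \p_t\eta+v_1\p_1\eta=v_2&&\text{on }\p\Omega_t,
\end{aligned}\right.
\end{equation}
where $v$, $p$, $\eta$ are the velocity, the pressure and the elevation of the surface. The vorticity $\omega=\p_1v_2-\p_2v_1$ is transported by $v$. Under the Taylor sign condition, the local theory is well understood with or without vorticity (see \cite{ITT,Lindblad,CS,ZZ,CL}). It gives a lifespan of order $1/\ve$ for data of size $\ve$.

When $\omega\equiv0$ and the data are small and localized, Wu \cite{Wu09} proved almost global existence. Global existence was proved by Ionescu and Pusateri \cite{IP} and by Alazard and Delort \cite{AD}, and then by Ifrim and Tataru \cite{IT}, building on \cite{HIT}.

When $\omega\not\equiv0$, much less is known. The lifespan $\ve^{-2}$ was obtained by Ifrim and Tataru \cite{IT19} for constant vorticity, and by Su \cite{Su} for a symmetric pair of point vortices travelling downward. Tu \cite{Tu} recently showed, for gravity-capillary waves of finite depth, that the vorticity gradient of small solutions can grow double exponentially.

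In several other models the lifespan depends only on the size $\dl$ of the vorticity. Ionescu and Lie \cite{IL} reached the time $c/\dl$ for the 3D Euler--Maxwell system. Hou and Yin \cite{HY} reached it for the 2D Euler equations of Chaplygin gases. For 3D gravity water waves, Ginsberg and Pusateri \cite{GP} reached the time $\dl^{-1+}$. To our knowledge, no result of this kind is available for 2D water waves. Here the waves decay only like $t^{-1/2}$, instead of $t^{-1}$ as in 3D. In this paper we prove such a result for vorticity supported in the interior of the fluid, and we go beyond the time $c/\dl$.

To measure the data, let $Z(t,\zeta)=\zeta+W(t,\zeta)$ be the conformal map from $\C_-=\{\Im\zeta<0\}$ onto $\Omega_t$ with $W|_\R\in L^2$. Points of $\R$ are denoted by $\al$. In these coordinates the Helmholtz decomposition of the velocity is
\begin{equation}\label{Helm}
Z_\zeta\,(v_1-iv_2)\circ Z=Q_\zeta+\cB\nu,\qquad
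\cB\nu(\zeta)=\frac1{2\pi i}\int_{\C_-}\Big(\frac1{\zeta-\xi}-\frac1{\zeta-\bar\xi}\Big)\nu(\xi)\,d^2\xi,
\end{equation}
where $\nu=|Z_\zeta|^2\,\omega\circ Z$ and $Q$ is holomorphic. The data are thus a triple $(W_0,Q_0,\omega_0)$, whose entries can be chosen independently. We call them smooth if $W_0,|D|^{1/2}Q_0\in H^\infty(\R)$ and $\omega_0\in C_0^\infty(\Omega_0)$. Set
\begin{equation}\label{size}
\ve=\|(W_0,|D|^{1/2}Q_0)\|_{H^{42}}+\|\al\,\p_\al(W_0,Q_0)\|_{H^3},\qquad \dl=\|\omega_0\|_{L^\infty}.
\end{equation}

\begin{theorem}\label{thm}
For each compact set $\Lambda\subset\C_-$ there is $\ve_0>0$ with the following property. For every $\kappa>0$ there is $\dl_0>0$ such that, if the data are smooth and
\[
\supp\omega_0\subset\Lambda,\qquad \ve\le\ve_0,\qquad 0<\dl\le\dl_0,
\]
then \eqref{Euler} has a unique smooth solution for $0\le t\le\kappa/\dl$. On this interval, $\supp\nu(t)$ stays in a compact subset of $\C_-$ which depends only on $\Lambda$ and $\kappa$, and
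\[
\sum_{k\le2}\|\p_\al^kW\|_{L^\infty}\le C\ve_0\w t^{-\frac12},\qquad
\|W-W^{[0]}\|_{H^4}+\|Q_\al-Q^{[0]}_\al\|_{H^3}\le\dl^{\frac1{40}}\w t^{-\frac8{15}}.
\]
Here $(W^{[0]},Q^{[0]})$ is the global irrotational solution with data $(W_0,Q_0)$.
\end{theorem}

\begin{remark}
If $T$ denotes the lifespan, Theorem \ref{thm} says that $\dl T\to\infty$ as $\dl\to0$, uniformly for $\ve\le\ve_0$. For instance, if $\dl=\ve^k$ or $\dl=\exp(-\ve^{-k})$ with $k>0$ and $\ve$ small, then $T\ge\ve^{-k}$ or $T\ge\exp(\ve^{-k})$ respectively.
\end{remark}

\begin{remark}
There is no assumption on the sign, the symmetry or the total circulation of $\omega_0$. Since $1/\dl$ is the turnover time of the vortex, the theorem covers arbitrarily many turnovers.
\end{remark}

\begin{remark}
We do not treat vorticity which reaches the free surface, and we make no claim about global existence or breakdown at later times.
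\end{remark}

We now comment on the proof. We follow the principle of Hou and Yin \cite{HY}. After a Helmholtz decomposition, the vorticity stays in a region where the dispersive part decays faster than it does elsewhere, so that the size of the waves drops out of the lifespan. In \cite{HY} this region is the interior of the sound cone. Here it is $|\al|\ll t$. Three further ingredients are needed.

$\bullet$ Because of the slow decay, the energy estimate must be cubic in the waves. It must also lose no derivative, although the vortex transports the surface. We use a good unknown which includes the rotational velocity. We then commute the equations with powers of an operator $\cL$ whose commutator with the projected material derivative $\cD$ is quadratic. The use of $\cD$ and $\cL$ is due to Wu \cite{Wu20}, who commutes with powers of $\cD$ in the irrotational case. Cubic estimates go back to \cite{Wu09,HIT}.

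$\bullet$ We do not redo the modified scattering analysis. Instead we compare with the irrotational flow by Alekseev's nonlinear variation of constants \cite{Alekseev} and the linearized estimate of \cite{HIT}. This comparison loses derivatives, and interpolation alone would stop at time $\dl^{-1+}$. We recover the loss by local smoothing on intervals of length $t^{1/3}$.

$\bullet$ Unlike in \cite{HY}, the local decay that we obtain is not integrable in time. Conservation of mass shows, however, that the wave velocity at depth is a time derivative plus an integrable term. A normal form plays a similar role for the vorticity equation in \cite{GP}.

Section \ref{s2} contains the equations, the cited results, the bootstrap assumptions and some multilinear estimates. The good unknown and the commutators are estimated in Section \ref{s3}, and local decay is proved in Section \ref{s4}. Section \ref{s5} gives the energy estimates and confines the vorticity. Theorem \ref{thm} is proved in Section \ref{s6}. The equations are derived in Appendix \ref{sA}.

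\section{Some preliminaries}\label{s2}

\subsection{The equations and the good unknown}

A function on $\R$ is called holomorphic if its spectrum lies in $(-\infty,0]$, and it is then identified with its extension to $\C_-$. Conjugates of such functions are called antiholomorphic. Let $P$ be the projection onto negative frequencies, $\bP=1-P$ and $\p=\p_\al$. On holomorphic functions, $i\p=|D|$. We write $H^{k,p}$ for the $L^p$ Sobolev spaces, $C^\gamma$ for the H\"older spaces, and $\|\cdot\|_p$ for the $L^p$ norm.

Put
\[
Y=\frac{W_\al}{1+W_\al},\quad \la=|1-Y|^2,\quad R=(1-Y)Q_\al,\quad
\Psi=\frac1\pi\int\arg(\al-\xi)\,\nu(\xi)\,d^2\xi .
\]
On $\R$ we have $\cB\nu=\Psi_\al$, which is real. The system \eqref{Euler} becomes
\begin{equation}\label{WQ}
W_t+F(1+W_\al)=0,\qquad Q_t+FQ_\al-iW+P[\la|Q_\al|^2]=K,\qquad \nu_t+\dive(c\,\nu)=0,
\end{equation}
where $Q$ is defined modulo constants and
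\begin{equation}\label{FK}
\begin{split}
&F=P[\la(Q_\al-\bar Q_\al)],\qquad c=|1-Y|^2\,\overline{(Q_\zeta+\cB\nu)}+F,\\
&K=-P\big[2\Psi_t+2(\Re F+\la\Re Q_\al)\Psi_\al+\la\Psi_\al^2\big].
\end{split}
\end{equation}
For $\nu=0$ this is the irrotational system of \cite{HIT,IT}.

The conjugate velocity on the surface is $U=R+(1-Y)\Psi_\al$. Our good unknown is $G=PU$. It is half a derivative smoother than $W_\al$, which need not be true of $R$. We also set
\begin{equation}\label{defs}
V=\bP U=\bP[(1-Y)\Psi_\al],\quad \theta=G-P[G\bar Y],\quad \sigma=Y-P[Y\bar Y],\quad b=2\Re\theta .
\end{equation}
Then $\la=1-2\Re\sigma$. The material derivative on the surface is $D_t=\p_t+b\p$, and
\begin{equation}\label{Dt}
\begin{aligned}
&D_tW=\bar U-b,&&D_tU=i(1+a)Y-ia,\\
&D_tY=-\la U_\al+(1-Y)M,\qquad&&D_t\la=(b_\al-M)\la .
\end{aligned}
\end{equation}
Here $1+a=-|Z_\al|\p_np$ is the Taylor coefficient. We have $M=M_0+2\Re((1-\bar Y)V_\al)$ and $a=a_0+a_1$, where
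\begin{align}
M_0&=2\Re P[G\bar Y_\al-Y\bar G_\al]=2\Re\big(\p P[G\bar Y]-G_\al\bar Y\big),\label{M0}\\
a_0&=2\Re\big(-iP[G\bar G_\al]\big)=i\bar GG_\al-i\p P[G\bar G],\label{a0}\\
a_1&=2\Re\big(i\bP[(\bar U-W_t)V_\al+(1+W_\al)V_t]\big).\label{a1}
\end{align}

\subsection{Known results}

We use the standard local theory in the following form (see \cite{ITT,Lindblad,CS,ZZ,CL}). Data with $\eta,v\in H^\infty$ and $\inf(-\p_np)>0$ give a unique smooth local solution, which conserves $\int_{\Omega_t}|v|^2+\int\eta^2$. The solution can be continued as long as $\|\eta\|_{H^{20}}+\|v\|_{H^{20}(\Omega_t)}$ stays bounded and $-\p_np$ stays bounded below. For the irrotational system, smooth solutions depend differentiably on smooth data; see \cite{HIT} for its local theory in the present coordinates.

We also use two results on irrotational waves. Write $\tau=\w t$.

\begin{lemma}[{\cite[Theorem 1]{IT}}]\label{lem:IT}
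If $\ve$ in \eqref{size} is small, the irrotational solution with data $(W_0,Q_0)$ is global, and
\[
\|W\|_{H^{2,\infty}}+\|R\|_{C^{5/4}}\le C_0\ve\tau^{-\frac12},\qquad
\|W\|_{H^1}+\|(t\p_t+2\al\p)W\|_2\le C\ve\tau^{C\ve^2}.
\]
\end{lemma}

The norm \eqref{size} dominates the weighted norm used in \cite{IT}. The first bound follows from the $L^\infty$ decay of $W$, $W_{\al\al}$, $R$ and $|D|^{3/2}R$ proved there.

\begin{lemma}[{\cite[Section 2]{HIT}}]\label{lem:HIT}
Let $(W,Q)$ be a smooth irrotational solution on $[s,t]$ with $\|W\|_{H^{2,\infty}}+\|R\|_{C^{5/4}}\le A(t')\ll1$ at each time $t'$. Then the solutions $(w,q)$ of the linearized system satisfy
\[
\|(w,q-Rw)(t)\|_{L^2\times\dot H^{1/2}}\le C\exp\Big(C\int_s^tA^2\,dt'\Big)\|(w,q-Rw)(s)\|_{L^2\times\dot H^{1/2}}.
\]
\end{lemma}

This is the cubic energy estimate for the linearized equation. Both control norms of \cite{HIT} are bounded by $CA$.

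\subsection{The bootstrap assumptions}

From now on $\ve$ stands for the fixed small number $\ve_0$, which bounds the data. Let
\[
A(t)=(C_0+2)\ve\tau^{-\frac12},\qquad E_n=\|W_\al\|_{H^n}+\|G\|_{H^{n+1/2}},\qquad
\Lambda_*=\{|\zeta|\le L,\ \Im\zeta\le-1/L\},
\]
where $L=L(\Lambda,\kappa)$ is chosen in Section \ref{s6}.

Let $(W^{[s]},Q^{[s]})$ be the irrotational solution which equals $(W,Q)$ at time $s$. Quantities attached to it carry the superscript $[s]$; note that $G^{[s]}=R^{[s]}$. We assume that $T\le\kappa/\dl$, that all these solutions exist up to time $T$, and that for $0\le s\le t\le T$,
\begin{equation}\label{boot}
\left\{\begin{aligned}
&\supp\nu(t)\subset\Lambda_*,\\
&\|W\|_{H^{2,\infty}}+\|G\|_{C^{5/4}}\le A,\qquad \|W^{[s]}\|_{H^{2,\infty}}+\|R^{[s]}\|_{C^{5/4}}\le A,\\
&E_{40}\le\tau^{\frac1{100}},\qquad E_{39}^{[s]}\le\tau^{\frac1{100}},\\
&\|W^{[s]}-W^{[0]}\|_2+\|Q^{[s]}_\al-Q^{[0]}_\al\|_{H^{-1}}\le\dl^{\frac1{30}}\tau^{-\frac35}.
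\end{aligned}\right.
\end{equation}

The constants in $\ls$ are absolute. Constants which may depend on $\Lambda,\kappa,L$ are denoted by $C_*$, and $\dl_*$ stands for $C_*\dl$. They may change from line to line. We choose $\dl_0$ last, and $\dl\tau\le\kappa+1$. Hence, for each fixed $\gamma>0$,
\begin{equation}\label{small}
\dl_*\tau^{1-\gamma}\ \text{ is as small as we wish.}
\end{equation}
In particular $\dl_*\le A^{4/3}$. Since $\omega$ is transported, $\|\nu\|_1+\|\nu\|_\infty\le C(\Lambda)\dl$.

Section \ref{s3} and Lemma \ref{lem:energy} apply to the true solution with $n=40$. They apply equally to each $(W^{[s]},Q^{[s]})$, with $n=39$ and $\dl_*=0$. We write
\[
E=E_n,\qquad \cR=(A^2+\dl_*)E+\dl_*.
\]

\subsection{The elementary multilinear estimates}

Let $S_j$, $j\ge0$, be smooth frequency cutoffs which equal $1$ for $|\xi|\le2^j$ and vanish for $|\xi|\ge2^{j+1}$. Put $S_j=0$ for $j<0$ and $\Delta_j=S_j-S_{j-1}$. Recall that if $s>0$ and $u_j$ has spectrum in $|\xi|\ls2^j$, then
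\begin{equation}\label{ball}
\Big\|\sum_j u_j\Big\|_{H^s}^2\ls\sum_j2^{2js}\|u_j\|_2^2.
\end{equation}

\begin{lemma}\label{lem:Hankel}
For $s>0$,
\begin{equation}\label{H1}
\|P[fh]\|_{H^s}\ls\|f\|_{H^s}\|h\|_\infty+\|f\|_\infty\|Ph\|_{H^s}.
\end{equation}
If $h$ is antiholomorphic, then
\begin{equation}\label{H2}
\|\p P[fh]\|_q\ls\|f\|_{C^{5/4}}\|h\|_q,\qquad q=2,\infty.
\end{equation}
\end{lemma}
\begin{proof}
We have
\[
P[fh]=\sum_jP[\Delta_jf\,S_{j+2}h]+\sum_{j\ge3}S_{j-3}f\,\Delta_jPh,
\]
so \eqref{H1} follows from \eqref{ball}. On functions with spectrum in $|\xi|\ls2^j$, the operator $\p P$ is a convolution with a kernel bounded by $C2^{2j}\w{2^j\al}^{-2}$. Its norm on $L^q$ is therefore $O(2^j)$. Summing in $j$ gives \eqref{H2}.
\end{proof}

\begin{lemma}\label{lem:tame}
Let $\mathcal T$ be an expression built from $f_1,\dots,f_r$, each occurring once. We allow products, $k$ applications of $\p P$, convolutions with kernels of bounded $L^1$ norm, and one final application of $P$. Then for $s>0$,
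\begin{equation}\label{tame1}
\|\mathcal T\|_{H^s}\ls\sum_i\|f_i\|_{H^{s+k}}\prod_{l\ne i}\|f_l\|_\infty .
\end{equation}
If $\mathcal T$ contains in addition one application of the commutator $[\p P,a]$, then
\begin{equation}\label{tame2}
\|\mathcal T\|_{H^s}\ls\|a\|_{C^{1/2}}\sum_i\|f_i\|_{H^{s+k+1/2}}\prod_{l\ne i}\|f_l\|_\infty+\|a\|_{H^{s+k+1}}\prod_l\|f_l\|_\infty .
\end{equation}
\end{lemma}
\begin{proof}
Write $\mathcal T(f)=\sum_j\big(\mathcal T(S_jf)-\mathcal T(S_{j-1}f)\big)$, where $a$ is truncated as well. The $j$th summand is a finite sum of terms in which one factor carries $\Delta_j$ and the others carry $S_j$ or $S_{j-1}$. Estimate the former factor in $L^2$ and the latter ones in $L^\infty$.

Each $\p P$ costs $C2^j$. By the kernel bound above, the commutator costs $C2^{j/2}\|a\|_{C^{1/2}}$ on $L^2$ and on $L^\infty$. When $\Delta_j$ falls on $a$, we expand the commutator instead and pay $C2^j$. We conclude by \eqref{ball}.
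\end{proof}

\section{Estimates of the good unknown and commutators}\label{s3}

\subsection{Estimates of the coefficients}

\begin{lemma}\label{lem:coef}
Under \eqref{boot}, we have
\begin{align}
&\|(W_\al,Y,G,\theta,\sigma,Q_\al,F,W_t)\|_{H^{4,8}}\ls A^{\frac23},\label{c1}\\
&\|\theta\|_{C^{5/4}}+\|(Y,\sigma)\|_{H^{1,\infty}}\ls A,\quad \|(Y,\sigma)\|_{H^n}\ls E,\quad\|\theta-G\|_{H^{n+1/2}}\ls AE,\label{c2}\\
&\|(\Psi_\al,\Psi_t,V,V_t)\|_{H^{n+4}}+\|a_1\|_{H^{3,8}}\le\dl_*,\qquad\|a_1\|_{H^{n+1/2}}\le\dl_*(1+E),\label{c3}\\
&\|M\|_{H^n}+\|a\|_{H^{n+1/2}}\ls AE+\dl_*(1+E),\label{c4}\\
&\|M\|_\infty+\|a\|_{H^{1,\infty}}+\|D_ta\|_\infty\ls A^2+\dl_*.\label{c5}
\end{align}
\end{lemma}
\begin{proof}
We have $AE^3\le1$. Thus the inequality $\|f\|_{H^{4,8}}\ls\|f\|_\infty^{3/4}\|f\|_{H^{16}}^{1/4}$ gives \eqref{c1} for $W_\al$ and $G$. For $k\ge1$, the space $H^{k,8}$ is an algebra on which $P$ is bounded, and it embeds in $H^{k-1,\infty}$. In these spaces each factor from \eqref{c1} therefore contributes $A^{2/3}$. We use this repeatedly.

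Every derivative of positive order of $\arg(\al-\xi)$ is bounded in each $H^k_\al$, uniformly for $\xi\in\Lambda_*$. Hence $\Psi_\al$ is $O(\dl_*)$ in each fixed $H^k$. The same holds for $V$, by the conjugate of \eqref{H1}, because $Y$ is holomorphic and bounded. Since $Q_\al=(1+W_\al)U-\Psi_\al$, we obtain \eqref{c1}. Then \eqref{defs} and \eqref{H1} give \eqref{c2}.

It follows that $|c|\le C_*$ on $\Lambda_*$ and that $Y_t=(1-Y)^2W_{t\al}$ is bounded in $H^{3,8}$. By \eqref{WQ},
\begin{equation}\label{Psit}
\Psi_t=\frac1\pi\int c\cdot\nabla_\xi\arg(\al-\xi)\,\nu\,d^2\xi .
\end{equation}
This bounds $\Psi_t$, and then $V_t=\bP[(1-Y)\Psi_{t\al}-Y_t\Psi_\al]$, by $\dl_*$ in each fixed $H^k$. Now \eqref{a1} and \eqref{H1} give \eqref{c3}.

The first forms of $M_0$ and $a_0$ in \eqref{M0}, \eqref{a0}, together with \eqref{H1}, give \eqref{c4}. The second forms and \eqref{H2} give $\|(M_0,a_0)\|_\infty\ls A^2$. The first form of $a_0$ and \eqref{H2} give $\|\p a_0\|_\infty\ls A^2$.

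It remains to bound $\p_ta$. By \eqref{Dt},
\[
G_t-iY=P[iaY-ia-bU_\al],
\]
which is $O(A^{4/3})$ in $H^{3,8}$. Replacing $G_t$ by $iY$ in $\p_ta_0$ produces exactly $-M_0$. The error is $O(A^2)$ in $H^{2,8}$. Hence $\|\p_ta_0\|_\infty\ls A^2$.

The bound for $G_t$ also shows, successively, that $Q_{t\al}$, $F_t$, $W_{tt}$ are bounded in $H^{3,8}$ and that $Y_{tt}$ is bounded in $H^{2,8}$. By the Calder\'on--Zygmund inequality, $\nabla\cB\nu$ and $\p_t\cB\nu=-\cB\dive(c\nu)$ are bounded in $L^2(\C_-)$. Therefore
\[
\|(\p_t+c\cdot\nabla)c\|_{L^2(\Lambda_*)}\le C_*.
\]
Differentiating \eqref{Psit} along the flow gives $\|\Psi_{tt}\|_{H^4}\le C_*\|\nu\|_2\le\dl_*$. So $V_{tt}$ and $\p_ta_1$ are $O(\dl_*)$ in $H^{1,8}$. This proves \eqref{c5}.
\end{proof}

\subsection{The equation of the good unknown}

On holomorphic functions, define
\[
\cD f=PD_tf,\qquad \cL f=iP[\la f_\al].
\]
For an arbitrary function $f$,
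\begin{equation}\label{DP}
\cD Pf=PD_tf-P[b\,\p\bP f].
\end{equation}
Since $\la W_\al=Y(1-\bar Y)$, we have $\cL W=i\sigma$. By \eqref{Dt},
\begin{equation}\label{DW}
\cD W=-\theta+\bar V .
\end{equation}

\begin{lemma}\label{lem:theta}
Under \eqref{boot}, we have $\cD\theta=P[(1+a)\cL W]+g$, where
\[
\|g\|_{H^{n+1/2}}\ls\cR,\qquad\|g_\al\|_\infty\ls A^2+\dl_* .
\]
\end{lemma}
\begin{proof}
Apply \eqref{DP} to $f=G(1-\bar Y)$, and use $D_tG=D_tU-V_t-bV_\al$. The projection $P$ annihilates products of antiholomorphic functions, so
\[
\cD\theta=P[(1-\bar Y)D_tU]-P[\theta(1-\bar Y)V_\al]-P[G\,D_t\bar Y]+P\big[\theta\,\p\bP[G\bar Y]\big].
\]
Put $\mu=D_t\bar Y+\bar G_\al$. We insert \eqref{Dt}, $Y(1-\bar Y)=\sigma-\bP[Y\bar Y]$ and $iPa_0=P[G\bar G_\al]$. The quadratic terms cancel, and we obtain
\[
g=iP\big[a(\bar Y-\bP[Y\bar Y])\big]-iPa_1-P[\theta(1-\bar Y)V_\al]-P[G\mu]+P\big[\theta\,\p\bP[G\bar Y]\big].
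\]
By \eqref{Dt}, $\mu=(1-\la)\bar G_\al-\la\bar V_\al+(1-\bar Y)M$. Each term of $g$ is thus at least cubic or contains a factor of size $\dl_*$. Hence $\|g\|_{H^{3,8}}\ls A^2+\dl_*$.

For the top order norm we apply \eqref{H1}. In the first, third and fifth terms the second factor is antiholomorphic. Its $L^\infty$ norm is $O(A)$, $O(\dl_*)$ and $O(A^2)$ respectively. For the last of these bounds, write $\p\bP=\p-\p P$ and use \eqref{H2}.

In the fourth term, $\|\mu\|_\infty\ls A^2+\dl_*$. Moreover $P\mu=P[b\bar Y_\al]=P[\theta\bar Y_\al]$, which is $O(AE)$ in $H^{n+1/2}$. Together with \eqref{c3} and \eqref{c4}, these bounds prove the lemma.
\end{proof}

\subsection{Estimates of the commutators}

\begin{lemma}\label{lem:comm}
Let $(f,s)=(W,1)$ or $(\theta,\frac12)$. Under \eqref{boot},
\begin{align}
&\|\cL^nf-|D|^nf\|_{H^s}\ls AE,\qquad \|[\cD,\cL^n]f\|_{H^s}\ls\cR,\label{k1}\\
&\big\|\cL^nP[a\cL W]-iP[a\la\,\p\cL^nW]\big\|_{H^{1/2}}+\|\cL^ng\|_{H^{1/2}}+\|\cL^n\bar V\|_{H^1}\ls\cR.\label{k2}
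\end{align}
\end{lemma}
\begin{proof}
Let $m=n-1+s\le n$. In both cases $\|f_\al\|_{H^m}\ls E$ and $\|f_\al\|_\infty\ls A$.

For any holomorphic $h$, the function $\cL^nh$ is built from $h_\al$ and $\la$ by $n-1$ applications of $\p P$ and a final $P$. Expand $\la=1+(\la-1)$ and apply \eqref{tame1}. This gives the first bound in \eqref{k1}. With Lemma \ref{lem:theta} and \eqref{c3}, it also gives the bounds for $\cL^ng$ and $\cL^n\bar V$.

Next,
\[
\cL^nP[a\cL W]=iP\big[\la(i\p P\la)^{n-1}\p P[ia\sigma]\big].
\]
Move the multiplication by $a$ outward through the $n$ operators $\p P$. The main term is $iP[a\la\p\cL^nW]$. The $n$ commutator terms are bounded by \eqref{tame2} with $k=n-1$ and $s=\frac12$, using \eqref{c2}, \eqref{c4} and \eqref{c5}. This proves \eqref{k2}.

Finally, let $\cC=[\cD,\cL]$. By \eqref{Dt}, $D_t(\la h_\al)=\la\p D_th-M\la h_\al$. Using \eqref{DP}, $b=\theta+\bar\theta$ and $\la=1-\sigma-\bar\sigma$, we find for holomorphic $h$
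\begin{equation}\label{C}
\cC h=-iP[M\la h_\al]-iP\big[\sigma\,\p\bP[\bar\theta h_\al]\big]+iP\big[\theta\,\p\bP[\bar\sigma h_\al]\big].
\end{equation}
We must estimate $\cL^j\cC\cL^{n-1-j}f$ in $H^s$. The first term of \eqref{C} contributes $O(\cR)$, by \eqref{tame1} with $k=n-1$, \eqref{c4} and \eqref{c5}.

For the second term, put $u^{(l)}=u-S_{l-3}u$. Comparing frequency supports, we have
\[
P\big[\sigma\,\p\bP[\bar\theta h_\al]\big]=\sum_{l\ge0}2^lP\big[\sigma^{(l)}\,(2^{-l}\p\bP\Delta_l)[\overline{\theta^{(l)}}h_\al]\big].
\]
The kernels of $2^{-l}\p\bP\Delta_l$ are uniformly bounded in $L^1$. Moreover
\[
\|\theta^{(l)}\|_\infty\ls2^{-\frac{5l}4}A,\quad\|\sigma^{(l)}\|_\infty\ls2^{-l}A,\quad\|\theta^{(l)}\|_{H^m}\ls2^{-\frac l2}E,\quad\|\sigma^{(l)}\|_{H^m}\ls E.
\]
By \eqref{tame1}, the $l$th summand contributes $O(2^{-l/4}A^2E)$, which is summable. The third term of \eqref{C} is treated in the same way.
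\end{proof}

\section{Improved local decay estimates}\label{s4}

The vortex feels the waves through
\[
\ell(t)=\|\w\al^{-1}Q_\al\|_{H^1}+\tau^{-\frac23}.
\]
The bootstrap assumptions directly give only $\ell\ls\tau^{-1/2}$. We improve this on average in time.

Write the first two equations of \eqref{WQ} as
\[
W_t+Q_\al=\cN_1,\qquad Q_t-iW=\cN_2+K,
\]
where $\cN_1=Q_\al-F(1+W_\al)$ and $\cN_2=-FQ_\al-P[\la|Q_\al|^2]$. These terms, and also $F-Q_\al$, are at least quadratic in $(W_\al,Q_\al)$. By \eqref{c1} and \eqref{c3},
\begin{equation}\label{N}
\|(\cN_1,F-Q_\al)\|_{H^{4,8}}\ls A^{\frac43}\le\tau^{-\frac23},\qquad\|K\|_{H^3}\le\dl_*.
\end{equation}
Interpolating between $H^{-1}$ and $H^{39}$ in \eqref{boot}, with weights $\frac9{10}$ and $\frac1{10}$, we get for small $\dl$
\begin{equation}\label{diff}
\|W^{[s]}-W^{[0]}\|_{H^4}+\|Q^{[s]}_\al-Q^{[0]}_\al\|_{H^3}\le\dl^{\frac1{40}}\tau^{-\frac8{15}}.
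\end{equation}
For $s=t$ this is a bound for the true solution.

\begin{lemma}\label{lem:local}
Under \eqref{boot}, for $0\le t\le T$,
\[
\int_0^t\ell\,dt'\ls\tau^{\frac13},\qquad\int_t^T\w{t'}^{-\frac12}\ell\,dt'\ls\tau^{-\frac16}.
\]
\end{lemma}
\begin{proof}
We begin with the irrotational solution. Lemma \ref{lem:IT} gives
\[
\|\w\al^{-1}W_t^{[0]}\|_2\ls\tau^{-1+C\ve^2},
\]
and $\|\w\al^{-1}W_t^{[0]}\|_{H^4}\ls1$ by \eqref{c1}. Interpolation and \eqref{N} yield
\begin{equation}\label{loc0}
\|\w\al^{-1}Q^{[0]}_\al\|_{H^1}\ls\tau^{-\frac34+C\ve^2}+\tau^{-\frac23}\ls\tau^{-\frac23}.
\end{equation}

Now let $w=W-W^{[0]}$, $q=Q_\al-Q_\al^{[0]}$ and $f_\pm=q\pm i|D|^{1/2}w$. Then
\[
(\p_t\pm i|D|^{\frac12})f_\pm=\p(\cN_2-\cN_2^{[0]}+K)\pm i|D|^{\frac12}(\cN_1-\cN_1^{[0]})=:h_\pm .
\]
By \eqref{c1}, $\|\cN_j-\cN_j^{[0]}\|_{H^3}\ls A^{2/3}\|(w_\al,q)\|_{H^3}$. Hence \eqref{diff}, \eqref{N} and \eqref{small} give
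\[
\|f_\pm\|_{H^2}\ls\tau^{-\frac8{15}},\qquad\|h_\pm\|_{H^2}\ls\tau^{-\frac13-\frac8{15}}.
\]
For holomorphic $f$, Plancherel's theorem in $t$ gives the local smoothing estimate (cf. \cite{KPV})
\[
\sup_\al\|e^{\pm it|D|^{1/2}}f(\al)\|_{L^2_t}\ls\||D|^{\frac14}f\|_2 .
\]
Let $t_0=0$, $t_{k+1}=t_k+\w{t_k}^{1/3}$ and $I_k=[t_k,t_{k+1}]\cap[0,T]$. By Duhamel's formula on $I_k$,
\[
\sup_\al\|(q,q_\al)\|_{L^2(I_k)}\ls\w{t_k}^{-\frac8{15}}.
\]
Since $\w\al^{-1}\in L^2$, the Cauchy--Schwarz inequality shows that
\[
\int_{I_k}\|\w\al^{-1}q\|_{H^1}\,dt\ls\w{t_k}^{\frac16-\frac8{15}}=(t_{k+1}-t_k)\w{t_k}^{-\frac7{10}}.
\]
With \eqref{loc0}, this gives $\int_{I_k}\ell\,dt\ls(t_{k+1}-t_k)\w{t_k}^{-2/3}$. Summation in $k$ completes the proof.
\end{proof}

The Poisson formula, \eqref{N} and \eqref{small} show that on each compact set $\Lambda'\subset\C_-$,
\begin{equation}\label{cloc}
|Q_\zeta|+|c|\le C(\Lambda')\,\ell .
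\end{equation}

\begin{lemma}\label{lem:compare}
Under \eqref{boot}, for $0\le s\le t\le T$,
\[
\|W^{[s]}-W^{[0]}\|_2+\|Q^{[s]}_\al-Q^{[0]}_\al\|_{H^{-1}}\le\dl_*\tau^{\frac13+C\ve^2}.
\]
\end{lemma}
\begin{proof}
By \eqref{Psit} and \eqref{cloc}, $\|\Psi_t\|_{H^1}\le\dl_*\ell$. We also have $\|\w\al\Psi_\al\|_{H^{1,\infty}}\le\dl_*$ and
\[
\|\Re F+\la\Re Q_\al-2\Re Q_\al\|_{H^{4,8}}\ls\tau^{-\frac23}.
\]
Hence \eqref{FK} gives $\|K\|_{H^1}\le\dl_*\ell$.

The pair $(w,q)=\p_s(W^{[s]},Q^{[s]})$ solves the irrotational system linearized at $(W^{[s]},Q^{[s]})$. By \eqref{WQ}, its value at time $s$ is $(0,K(s))$. Lemma \ref{lem:HIT} gives
\[
\|w(t)\|_2+\|q_\al(t)\|_{H^{-1}}\ls\|(w,q-R^{[s]}w)(t)\|_{L^2\times\dot H^{1/2}}\le\dl_*\tau^{C\ve^2}\ell(s).
\]
Integrate in $s$ and apply Lemma \ref{lem:local}.
\end{proof}

\section{Energy estimates}\label{s5}

\subsection{The cubic energy estimate}

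Let $\Sigma=\cL^nW$, $\Theta=\cL^n\theta$, and
\[
\cE=\int(1+a)\la|\Sigma_\al|^2\,d\al+\int i\Theta_\al\bar\Theta\,d\al .
\]
The second integral equals $\|\Theta\|_{\dot H^{1/2}}^2$.

\begin{lemma}\label{lem:energy}
Under \eqref{boot}, we have $\cE^{1/2}\ls E\ls\cE^{1/2}+\ve$ and $\frac{d}{dt}\cE\ls E\cR$.
\end{lemma}
\begin{proof}
By \eqref{k1} and \eqref{c2}, $\cE^{1/2}\ls E$ and
\[
\|W_\al\|_{\dot H^n}+\|G\|_{\dot H^{n+1/2}}\ls\cE^{\frac12}+AE.
\]
The physical energy is conserved and $\|\cB\nu\|_{L^2(\C_-)}\le\dl_*$. Therefore $\|W\|_2+\|Q\|_{\dot H^{1/2}}\ls\ve$. By interpolation, for every $\gamma>0$,
\[
\|W_\al\|_2+\|G\|_2\le\gamma E+C_\gamma\ve.
\]
Taking $\gamma$ small proves the first assertion.

By \eqref{DW} and Lemmas \ref{lem:theta} and \ref{lem:comm},
\begin{equation}\label{sys}
\cD\Sigma=-\Theta+h_1,\qquad\cD\Theta=iP[(1+a)\la\Sigma_\al]+h_2,\qquad\|h_1\|_{H^1}+\|h_2\|_{H^{1/2}}\ls\cR .
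\end{equation}
Since $b$ is real and $\Theta$ is holomorphic,
\[
\frac d{dt}\int i\Theta_\al\bar\Theta=2\Re\int i\Theta_\al\overline{\cD\Theta}
=2\Re\int(1+a)\la\Theta_\al\bar\Sigma_\al+O(E\cR).
\]
On the other hand, $D_t\la=(b_\al-M)\la$ implies
\[
\frac d{dt}\int(1+a)\la|\Sigma_\al|^2=\int\la\big(D_ta-(1+a)M\big)|\Sigma_\al|^2+2\Re\int(1+a)\la\,(D_t\Sigma)_\al\bar\Sigma_\al .
\]
The first integral on the right is $O(E\cR)$ by \eqref{c5}. In the second one we insert
\[
D_t\Sigma=-\Theta+h_1+\bP[\bar\theta\Sigma_\al].
\]
The contribution of $-\Theta$ cancels the main term above, and that of $h_1$ is $O(E\cR)$.

The product of two antiholomorphic $L^2$ functions has integral zero. So in the last contribution we may replace $(1+a)\la$ by $(1+a)\la-1$, which is $O(A)$ in $L^\infty$. By the conjugate of \eqref{H2}, $\|\p\bP[\bar\theta\Sigma_\al]\|_2\ls AE$. This contribution is thus $O(A^2E^2)$.
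\end{proof}

\subsection{Estimates of the support of the vorticity}

\begin{lemma}\label{lem:support}
There is $L_0=L_0(\Lambda,\kappa)$, independent of $L$, with the following property. If \eqref{boot} holds, $\ve$ is small in terms of $\Lambda$, and $\dl$ is small in terms of $\Lambda,\kappa,L,\ve$, then
\[
\supp\nu(t)\subset\{|\zeta|\le L_0,\ \Im\zeta\le-1/L_0\}\qquad\text{for }0\le t\le T.
\]
\end{lemma}
\begin{proof}
Write $W=x+iy$ on $\R$. The first equation in \eqref{WQ} and $\Im F=\la\Im Q_\al$ give the conservation of mass in the form
\[
-\Im Q_\al=\Im(Z_t\bar Z_\al)=\p_t\big(y(1+x_\al)\big)-\p(yx_t).
\]
A holomorphic function is $2iP$ applied to its imaginary part. Hence
\begin{equation}\label{mass}
Q_\zeta=-\p_t\Xi+2i\p_\zeta P[yx_t],\qquad\Xi=W+2iP[yx_\al].
\end{equation}
The kernel of $\p_\zeta P$ is a multiple of $(\al-\zeta)^{-2}$. So on a compact set $\Lambda'\subset\C_-$, by \eqref{c1} and \eqref{N},
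\[
|\Xi|+|\Xi_\zeta|\le C(\Lambda')A,\qquad
|\p_\zeta P[yx_t]|\le C(\Lambda')\|y\|_\infty\|\w\al^{-1}W_t\|_2\le C(\Lambda')A\ell .
\]

Let $X(t)=Z(t,\xi(t))$ be a fluid particle in the support of $\omega$. Then $\dot\xi=c(t,\xi)$, and the derivative of $\bar X$ is $(1-Y)(Q_\zeta+\cB\nu)$ evaluated at $\xi$. While $\xi$ stays in $\Lambda'$, \eqref{mass} and \eqref{cloc} give
\[
\Big|\frac d{dt}\big(\bar X+\Xi(t,\xi)\big)-\cB\nu(\xi)\Big|\le C(\Lambda')A\ell .
\]
Since $|X-\xi|\le A$, Lemma \ref{lem:local} implies, for $t\ge t_1$,
\begin{equation}\label{path}
\Big|\xi(t)-\xi(t_1)-\int_{t_1}^t\overline{\cB\nu(\xi)}\,dt'\Big|\le C(\Lambda')\,\ve\w{t_1}^{-\frac16}.
\end{equation}

The function $\cB\nu$ is the Cauchy transform of the odd extension of $\nu$. It is therefore bounded and log-Lipschitz with constant $C(\Lambda)\dl$ (see \cite[Chapter 8]{MB}). It is also real on $\R$. Thus
\begin{equation}\label{logLip}
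|\cB\nu|\le C(\Lambda)\dl,\qquad|\Im\cB\nu(\zeta)|\le C(\Lambda)\dl\,|\Im\zeta|\big(1+\big|\log|\Im\zeta|\big|\big).
\end{equation}

First let $t\le\dl^{-1/2}$. Take $t_1=0$, and let $\Lambda'$ be the closed neighbourhood of $\Lambda$ of radius $\frac12\operatorname{dist}(\Lambda,\R)$. By \eqref{path}, \eqref{logLip} and continuity, $\xi(t)$ stays in $\Lambda'$ if $\ve$ and $\dl$ are small. This is the only place where $\ve_0$ depends on $\Lambda$.

For later times take $t_1=\dl^{-1/2}$ and $\Lambda'=\Lambda_*$. Let
\[
\tilde\xi(t)=\xi(t_1)+\int_{t_1}^t\overline{\cB\nu(\xi)}\,dt'.
\]
By \eqref{path}, $|\tilde\xi-\xi|\le C_*\dl^{1/12}\le1/(2L)$. So $\rho=-\Im\tilde\xi$ lies between $\frac12|\Im\xi|$ and $\frac32|\Im\xi|$. Then \eqref{logLip} gives
\[
|\dot{\tilde\xi}|\le C(\Lambda)\dl,\qquad|\dot\rho|\le C(\Lambda)\dl\,\rho(1+|\log\rho|).
\]
As $\dl t\le\kappa$, we obtain $|\tilde\xi|\le C(\Lambda)(1+\kappa)$ and $|\log\rho|\le C(\Lambda)e^{C(\Lambda)\kappa}$. These bounds do not involve $L$, and the lemma follows.
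\end{proof}

\section{Proof of Theorem \ref{thm}}\label{s6}

Fix $\ve=\ve_0$ small in terms of $\Lambda$. Given $\kappa$, take $L=2L_0$, and then take $\dl_0$ small.

At $t=0$ we have $E_{40}\ls\ve$. Formulas \eqref{a0} and \eqref{a1} involve only quantities determined by the data, so the estimate of $a$ in Lemma \ref{lem:coef} gives the Taylor sign condition. By the local theory, \eqref{boot} holds for some $T>0$. We now assume \eqref{boot} for some $T\le\kappa/\dl$ and improve each of its lines.

The first line is improved by Lemma \ref{lem:support}.

For the second line, Lemma \ref{lem:IT}, \eqref{diff} and \eqref{c1} give
\[
\|W^{[s]}\|_{H^{2,\infty}}+\|R^{[s]}\|_{C^{5/4}}\le C_0\ve\tau^{-\frac12}+C\dl^{\frac1{40}}\tau^{-\frac8{15}}\le(C_0+\tfrac12)\ve\tau^{-\frac12}.
\]
Take $s=t$ and use $\|G-R\|_{H^{4,8}}\le\dl_*$ and \eqref{small}. This gives the bound for the true solution, with the constant $C_0+1$.

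For the third line, Lemma \ref{lem:energy} shows that $e=(\cE+\ve^2)^{1/2}$ satisfies
\[
\dot e\ls(A^2+\dl_*)e+\dl_*.
\]
For the irrotational solutions the same inequality holds with $\dl_*=0$. Also $E_{39}^{[s]}(s)\ls E_{40}(s)+\ve$, because $R=G-P[(1-Y)\Psi_\al]$. Since $A^2\ls\ve^2/\tau$, Gronwall's inequality gives
\[
E_{40}(t)+E_{39}^{[s]}(t)\ls(\ve+\dl_*t)e^{\dl_*t}\tau^{C\ve^2}.
\]
Here $C$ is absolute, so we may assume $C\ve^2\le1/200$. For $t\le\dl^{-1/2}$ the right side is $O(\ve\tau^{1/200})$. For $t\ge\dl^{-1/2}$ it is at most
\[
C_*\tau^{\frac1{200}}\le C_*\dl^{\frac1{400}}\tau^{\frac1{100}}.
\]
In both cases $E_{40}+E_{39}^{[s]}\le\frac12\tau^{1/100}$.

For the fourth line, we may assume $\frac{14}{15}+C\ve^2\le\frac{19}{20}$. Lemma \ref{lem:compare} then bounds its left side by
\[
\dl_*\tau^{\frac{19}{20}}\tau^{-\frac35}\le C_*\dl^{\frac1{20}}\tau^{-\frac35}\le\tfrac12\dl^{\frac1{30}}\tau^{-\frac35}.
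\]

It remains to check that the solutions can be continued past $T$. The Taylor coefficient stays close to $1$ by \eqref{c5}. The norms of $\eta$ and of the potential part of $v$ in the continuation criterion are controlled by $E_{40}$ and the conserved energy.

Near its support, $\omega$ is transported by its planar Biot--Savart field plus a harmonic field whose derivatives are bounded. Since $\|\omega\|_\infty$ is conserved, the usual logarithmic estimate \cite[Chapter 3]{MB} bounds $\|\omega\|_{H^{19}}$ on $[0,T]$. Hence $\|v\|_{H^{20}(\Omega_t)}$ is bounded.

The irrotational solutions continue as well, uniformly for $s$ in the compact interval $[0,T]$. By continuity, \eqref{boot} holds with $T=\kappa/\dl$. The estimates in Theorem \ref{thm} are contained in \eqref{boot} and \eqref{diff}. \qed

\appendix
\section{Derivation of the equations in holomorphic coordinates}\label{sA}

Let $\mathcal U=Z_\zeta\,(v_1-iv_2)\circ Z$. Both $\mathcal U$ and $\cB\nu$ have $\p_{\bar\zeta}$ derivative $-\frac i2\nu$ in $\C_-$, which proves \eqref{Helm}.

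Define the holomorphic function $F=-Z_t/Z_\zeta$. A particle $Z(t,\xi(t))$ has velocity $\overline{\mathcal U/Z_\zeta}$, so $\dot\xi=c$. The measure $\omega\,dx$ is carried by the flow, which gives the equation for $\nu$.

The kinematic condition says that on $\R$ the function
\[
b=c=\la(\bar Q_\al+\Psi_\al)+F=(1-Y)\bar U+F
\]
is real. Thus $\Im F=\la\Im Q_\al$, which is the formula for $F$ in \eqref{FK}. Moreover $\bP b=\bP[(1-Y)\bar U]$, so $Pb=P[(1-\bar Y)G]=\theta$. The identity $\la-1=-\bar Y-Y(1-\bar Y)$ gives $P[\la-1]=-\sigma$.

Near the surface the flow is irrotational, and its potential has boundary value $\Re Q+\Psi$. Bernoulli's law on the surface reads, up to a function of $t$,
\[
\Re\big(Q_t+\Psi_t+F(Q_\al+\Psi_\al)\big)+\tfrac12\la|Q_\al+\Psi_\al|^2+\Im W=0 .
\]
Applying $2P$ gives the second equation in \eqref{WQ}.

By the definition of $b$, we have $D_tZ=\bar U$. Hence $D_tW=\bar U-b$ and
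\[
D_t(1-Y)=(1-Y)\big(b_\al-(1-Y)\bar U_\al\big).
\]
Define $M=2\Re((1-\bar Y)U_\al)-b_\al$. This gives the equations for $Y$ and $\la$ in \eqref{Dt}. Inserting $U=G+V$ and $b=2\Re\theta$ gives \eqref{M0}.

On the surface $\nabla p$ is normal, so Euler's equation becomes
\[
D_tU-i=-i(1+a)(1-Y)
\]
with $a$ real. This is the equation for $U$ in \eqref{Dt}. Multiplying it by $Z_\al$ and using $bZ_\al=\bar U-W_t$, we obtain
\[
iW_\al-ia=Z_\al U_t+(\bar U-W_t)U_\al .
\]
The functions $W_\al$, $Z_\al G_t$, $W_tG_\al$ and $\bar VG_\al$ are holomorphic. Therefore
\[
\bP a=i\bP[\bar GG_\al]+i\bP[(\bar U-W_t)V_\al+Z_\al V_t].
\]
Since $a=2\Re\bP a$, this proves \eqref{a0} and \eqref{a1}.

\end{document}
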